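\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathtools,geometry,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}{Conjecture}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\O}{\mathfrak{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\NI}{\mathcal{N}}
\newcommand{\Ztop}{Z^{\mathrm{top}}}
\newcommand{\chit}{\chi_{\mathrm{top}}}
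\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\re}{Re}

\title[Simple singularities and smallest poles]{Simple singularities and the smallest poles of\\ Igusa and topological zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Igusa zeta functions, topological zeta functions, poles, $p$-adic asymptotics, simple singularities}
\subjclass[2020]{11S40, 11S80, 11D79, 14B05, 32S25}

\begin{document}

\begin{abstract}
We study the poles of the Igusa and topological zeta functions of a function in $n$ variables through the $p$-adic valuations of oscillatory integrals. For $n\geq3$ we show that a pole with real part less than $-\frac{n-1}{2}$ can only come from a simple (ADE) singularity. Such a pole has order one and real part $-\frac{n-1}{2}-\frac1\kappa$, where $\kappa$ is the Coxeter number. This proves a conjecture of Segers and Veys, as well as its $p$-adic analogue due to Segers, in every dimension and over every $p$-adic field. Both were known for $n\leq 3$. Together with work of Lemahieu, Segers, and Veys, it determines all numbers that occur as a pole of a topological zeta function in $n$ variables.
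\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\subsection*{Zeta functions of hypersurfaces}

Let $\K$ be a finite extension of $\Q_p$ with valuation ring $\O$, uniformizer $\pi$, and residue field $\F_q$. For $f\in\O[x_1,\dots,x_n]$, let $M_i(f)$ be the number of solutions of $f=0$ in $(\O/\pi^i\O)^n$. Igusa \cite{Igusa} studied these numbers by means of an integral. For a $\K$-analytic function $f$ on a compact open set $X\subseteq\K^n$ and a character $\chi$ of $\O^\times$ of finite order, his zeta function is
$$ Z_{f,\chi}(s)\coloneqq\int_X\chi(\ac f(x))\,|f(x)|^s\,dx\qquad(\re s>0), $$
where $\ac y=y\pi^{-\ord y}$ and $\chi(\ac 0)=0$. We write $Z_f$ when $\chi$ is trivial. For a polynomial $f$ and $X=\O^n$, the function $Z_f$ carries the same information as the sequence $M_i(f)$. Its largest pole governs the size of these numbers, and its smallest pole governs the power of $q$ that divides them.

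Denef and Loeser \cite{DL} found a complex counterpart. Let $f\neq0$ be a holomorphic germ on $(\C^n,0)$ with $f(0)=0$, and let $g$ be an embedded resolution of $f$. Let $E_i$, $i\in S$, be the components of $(f\circ g)^{-1}(0)$, and let $N_i$ and $\nu_i-1$ be the multiplicities of $f\circ g$ and $g^*dx$ along $E_i$. The local topological zeta function of $f$ is
$$ \Ztop_f(s)\coloneqq\sum_{I\subseteq S}\chit(F_I)\prod_{i\in I}\frac1{N_is+\nu_i},\qquad F_I\coloneqq g^{-1}(0)\cap\bigcap_{i\in I}E_i\setminus\bigcup_{i\notin I}E_i, $$
where $\chit$ is the Euler characteristic. It does not depend on $g$. Most of the candidates $-\nu_i/N_i$ are not poles, and one would like to know which numbers can occur.

\subsection*{Notation}

The valuation $\ord$ satisfies $\ord\pi=1$. It is extended to an algebraic closure $\overline\K$, and to vectors by taking the minimum over the coordinates. The Haar measure gives $\O^d$ volume $1$. We put
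$$ B_d\coloneqq(\pi\O)^d,\qquad \D_d\coloneqq\{a\in\overline\K^d\mid\ord a>0\},\qquad R_d\coloneqq\O[[x_1,\dots,x_d]]. $$
Elements of $R_d$ converge on $\D_d$. The maximal ideal of $R_d$ is $\m$, and $R_d$ is compact in the $\m$-adic topology. A \emph{ball} is a coset of some $\pi^r\O^d$. The ring of convergent power series over $\K$ is $\K\{x\}$.

We fix an embedding of $\overline\Q\subset\C$ into $\C_p$ and write $v_q$ for the resulting valuation on $\overline\Q$, normalized by $v_q(q)=1$. We also fix an additive character $\psi$ of $\K$ that is trivial on $\O$ but not on $\pi^{-1}\O$. For $z\in\K$ we put $m(z)\coloneqq\max\{0,-\ord z\}$.

\subsection*{Setup of the paper}

We work with the oscillatory integrals
$$ \E_f(z;U)\coloneqq\int_U\psi(zf(x))\,dx\qquad(z\in\K) $$
over compact open sets $U$. For $h\in R_d$ we abbreviate $\E_h(z)\coloneqq\E_h(z;B_d)$. These integrals are algebraic numbers. If $U\subseteq B_d$ is a union of cosets of $\pi^k\O^d$, then $\E_h(z;U)$ is $q^{-d\max\{k,m(z)\}}$ times a sum of roots of unity. This gives the \emph{trivial bound}
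\begin{equation}\label{trivial}
v_q(\E_h(z;U))\geq-d\max\{k,m(z)\}.
\end{equation}

A critical point $a$ of $f$ is \emph{isolated} if the partial derivatives of $f$ generate an ideal of finite codimension in $\overline\K[[x-a]]$. This codimension is the Milnor number. For $n\geq2$, a zero of $f$ is a \emph{simple singularity} if, over an algebraic closure, a formal change of coordinates at that point turns $f$ into $g(x_1,x_2)+x_3^2+\dots+x_n^2$ with $g$ in the following table. The last row lists the \emph{Coxeter number} $\kappa$.
$$
\begin{array}{c|ccccc}
 &A_k\ (k\geq1)&D_k\ (k\geq4)&E_6&E_7&E_8\\ \hline
g&x_1^{k+1}+x_2^2&x_1^{k-1}+x_1x_2^2&x_1^4+x_2^3&x_1^3x_2+x_2^3&x_1^5+x_2^3\\
\kappa&k+1&2k-2&12&18&30
\end{array}
$$
We will twice use the following fact, valid in characteristic $0$.
\begin{equation}\label{radical}
\text{If $f\in\K\{x\}$ and $f(0)=0$, then a power of $f$ lies in $(\partial_1f,\dots,\partial_nf)$.}
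\end{equation}
See \cite[Section 7.1]{HS} for $\K[[x]]$. The statement for $\K\{x\}$ follows by faithful flatness.

\subsection*{Rationality and poles}

By Igusa's theorem, $Z_{f,\chi}$ is a rational function of $t=q^{-s}$ with algebraic coefficients. Each pole $t_0=q^{-s_0}$ satisfies $t_0^N=q^\nu$ for some positive integers $N$ and $\nu$; see \cite[(2.2)]{Seg1} for analytic $f$. Hence
\begin{equation}\label{valpole}
v_q(t_0)=-\re s_0 .
\end{equation}
The poles far to the left in the $s$-plane are thus the ones that are $p$-adically close to $t=0$.

Suppose that $f(X)\subseteq\O$ and that the zero set of $f$ has measure zero. Define
$$ A_{f,\chi}(t)\coloneqq\sum_{m\geq0}a_mt^m,\qquad a_m\coloneqq\int_{\O^\times}\chi(u)^{-1}\E_f(u\pi^{-m};X)\,du . $$
If $\chi$ is nontrivial of conductor $e$, then $\int_{\O^\times}\chi(u)^{-1}\psi(uy)\,du$ equals $\gamma\chi(\ac y)$ for $\ord y=-e$ and vanishes otherwise. Here $\gamma\neq0$ is a Gauss sum. If $\chi$ is trivial, this integral is $1-q^{-1}$ for $\ord y\geq0$, is $-q^{-1}$ for $\ord y=-1$, and vanishes otherwise. Exchanging the integrals gives the standard relations (compare \cite[Section 1.4]{DenRep})
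\begin{equation}\label{AZ}
\begin{aligned}
A_{f,\chi}(t)&=\gamma\,t^eZ_{f,\chi}&&(\chi\neq1),\\
(1-t)A_{f,1}(t)&=(1-q^{-1})\vol(X)-t(1-q^{-1}t)Z_f .
\end{aligned}
\end{equation}
So $A_{f,\chi}$ and $Z_{f,\chi}$ have the same poles, with the same orders, away from $t=0,1,q$.

\begin{example}\label{realize}
For every $\K$ and all $n,i\geq2$, the number $-\frac{n-1}2-\frac1i$ is a pole of some $Z_f$ with $X=\O^n$. We start in low dimension.
\begin{itemize}
\item For $f=x_1^i$ we have $Z_f=(1-q^{-1})/(1-q^{-1}t^i)$, with a pole at $s=-\frac1i$.
\item For $f=x_1x_2$ we have $\E_f(z;\O^2)=q^{-m(z)}$. Both $Z_f$ and $A_{f,1}$ have a pole at $s=-1$.
\item For $f=x_1^2+x_2^i$ with $i\geq3$, homogeneity shows that $(1-q^{-i-2}t^{2i})Z_f$ is the integral of $|f|^s$ over $\O^2\setminus(\pi^i\O\times\pi^2\O)$. This set contains no critical point, so the integral is finite and positive for real $s>-1$. Hence $-\frac12-\frac1i$ is a pole.
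\end{itemize}
Adding a product $y_1y_2$ of two new variables to $f$ replaces $A_{f,1}(t)$ by $A_{f,1}(q^{-1}t)$. This moves the poles one unit to the left, and \eqref{AZ} gives the claim for all $n$.
\end{example}

\subsection*{The smallest poles}

Let $\mathcal P_n$ be the set of all poles of the functions $\Ztop_f$ for germs $f$ in $n\geq2$ variables. Let $\mathcal P_n^\K$ be the set of real parts of poles of the functions $Z_f$ for $\K$-analytic $f$ in $n$ variables. The following two statements were put forward as expectations.

\begin{conjecture}[Segers--Veys (2004) {\cite[(1.5)]{SV}}]\label{conjtop}
For every $n\geq2$,
$$ \mathcal P_n\cap\left(-\infty,-\tfrac{n-1}2\right)=\left\{-\tfrac{n-1}2-\tfrac1i\ \middle|\ i\in\Z_{\geq2}\right\}. $$
\end{conjecture}

\begin{conjecture}[Segers (2006) {\cite[(1.4)]{Seg1}}]\label{conjpadic}
The same equality holds for $\mathcal P_n^\K$.
\end{conjecture}

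The papers \cite{SV,Seg1} prove these statements for $n=2$ and $n=3$ by following an embedded resolution and showing that certain residues vanish. Characters are treated for $n=3$ in \cite{Seg3}. In arbitrary dimension, Segers \cite{Seg2} excluded poles with real part less than $-\frac n2$, and \cite{SVV} gives a motivic version of that bound. Lemahieu, Segers, and Veys \cite{LSV} proved the inclusion $\supseteq$ in Conjecture \ref{conjtop}. They also showed that $\mathcal P_n$ contains every rational number in $[-\frac{n-1}2,0)$. For $n\geq4$ we know of no earlier restriction on the poles between $-\frac n2$ and $-\frac{n-1}2$.

We prove both conjectures, and we identify the integer $i$. In the next two theorems the value $-1$ has to be set aside only when $n=2$.

\begin{thmx}\label{thmA}
Let $n\geq2$, let $f$ be $\K$-analytic on a compact open set $X\subseteq\K^n$, and let $\chi$ be any character. Let $s_0$ be a pole of $Z_{f,\chi}$ with $\re s_0<-\frac{n-1}2$ and $\re s_0\neq-1$. Then $s_0$ has order one, and $f$ has a simple singularity in $X$ whose Coxeter number $\kappa$ satisfies
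$$ \re s_0=-\frac{n-1}2-\frac1\kappa . $$
\end{thmx}

\begin{thmx}\label{thmB}
Let $n\geq2$ and let $f\neq0$ be a holomorphic germ on $(\C^n,0)$ with $f(0)=0$. Let $s_0<-\frac{n-1}2$ be a pole of $\Ztop_f$ with $s_0\neq-1$. Then $s_0$ has order one, $f$ has a simple singularity at the origin, and $s_0=-\frac{n-1}2-\frac1\kappa$ for its Coxeter number $\kappa$.
\end{thmx}

\noindent Combining these with Example \ref{realize} and \cite{LSV}, we obtain the following.

\begin{corollary}
Conjectures \ref{conjtop} and \ref{conjpadic} are true. For every $n\geq2$,
$$ \mathcal P_n=\left\{-\tfrac{n-1}2-\tfrac1i\ \middle|\ i\in\Z_{\geq2}\right\}\cup\left(\Q\cap\left[-\tfrac{n-1}2,0\right)\right). $$
\end{corollary}

\begin{remark}
The number $\frac{n-1}2+\frac1\kappa$ is the sum of the weights of the normal form. Its negative is therefore a root of the local Bernstein--Sato polynomial \cite{Yano}. So the poles in Theorems \ref{thmA} and \ref{thmB} obey the strong monodromy conjecture. We make no claim about the poles of the motivic zeta function.
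\end{remark}

\noindent Both theorems rest on a divisibility estimate that is uniform in the function. Let $\NI_d$ be the set of all $h\in R_d$ that have no isolated critical point in $\D_d$.

\begin{thmx}\label{thmC}
For every $d\geq1$ and $\varepsilon>0$ there is a constant $C=C(\K,d,\varepsilon)$ such that
$$ v_q(\E_h(z))\geq-\left(\frac{d-1}2+\varepsilon\right)m(z)-C\qquad\text{for all }h\in\NI_d\text{ and }z\in\K . $$
\end{thmx}

\noindent The example $x_1^2+\dots+x_{d-1}^2$ shows that $\frac{d-1}2$ cannot be lowered.

Our strategy comes from Reunbrouck's work on subalgebra zeta functions \cite{Reu}, continued in \cite{PR}. There the smallest pole is read off from $p$-adic asymptotics, and the divisibility comes from playing a multiplicative action by weighted dilations against an additive action. The link between small poles and divisibility appears earlier in \cite{Seg1,Seg2}. The dilations in \cite{Reu} come from a grading. We have no grading, so we let dilations act on the compact space $R_d$ of all functions and choose them according to a limit function. Limits of power series were used for log canonical thresholds by de Fernex and Musta\c{t}\u{a} \cite{dFM}, and uniform estimates under perturbation of the phase were studied over the reals by Karpushkin \cite{Kar}.

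We prove Theorem \ref{thmC} in Section \ref{sec1}, Theorem \ref{thmA} in Section \ref{sec2}, and Theorem \ref{thmB} in Section \ref{sec3}.

\section{Functions without isolated critical points}\label{sec1}

\subsection{Charts and limits}

\begin{definition}
A \emph{chart of cost $V$} is a tuple $\Phi\in(\pi R_d)^d$ that is injective on $B_d$ and whose Jacobian determinant lies in $\pi^VR_d^\times$.
\end{definition}

\noindent For example, if $a\in B_d$ and $r\geq1$, then $\Phi(y)=a+\pi^ry$ is a chart of cost $dr$, and $\Phi(B_d)$ is the ball $a+\pi^{r+1}\O^d$. For every chart $\Phi$,
\begin{equation}\label{close}
h-h_0\in\m^M\quad\Longrightarrow\quad h\circ\Phi-h_0\circ\Phi\in\pi^MR_d .
\end{equation}

\begin{lemma}\label{chart}
Let $\Phi$ be a chart of cost $V$. Suppose that $h\circ\Phi=b+ch'$ with $h,h'\in R_d$, $b,c\in\O$, and $c\neq0$. Then
$$ \E_h(z;\Phi(B_d))=q^{-V}\psi(bz)\,\E_{h'}(cz). $$
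If $h\in\NI_d$, then $h'\in\NI_d$.
\end{lemma}

\begin{proof}
The formula is a change of variables. The map $\Phi$ sends $\D_d$ into $\D_d$, and its Jacobian vanishes nowhere on $\D_d$. It therefore induces isomorphisms of completed local rings, and it sends isolated critical points of $h'$ to isolated critical points of $h$.
\end{proof}

\noindent The next lemma says that isolated critical points survive small perturbations. We will apply it to limits of elements of $\NI_d$.

\begin{lemma}\label{persist}
Suppose that $h_0\in R_d$ has an isolated critical point in $B_d$. Then $h_0$ does not lie in the closure of $\NI_d$.
\end{lemma}

\begin{proof}
After a translation, the critical point is $0$. Let $J=(\partial_1h_0,\dots,\partial_dh_0)\subseteq R_d$, and choose $\mu$ such that $x_i^\mu\in J\K[[x]]$ for all $i$. The localization of $R_d$ at the prime $(x_1,\dots,x_d)$ has completion $\K[[x]]$. By faithful flatness there is $u\in R_d$ with $u(0)\neq0$ and $ux_i^\mu\in J$ for all $i$.

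Take $r>\ord u(0)$, so that $u(\pi^ry)$ is $u(0)$ times a unit of $R_d$. Put $F_j(y)=(\partial_jh_0)(\pi^ry)$ and $e=\ord u(0)+r\mu$. Then there are $a_{ij}\in R_d$ with
$$ \pi^ey_i^\mu=\sum_ja_{ij}F_j . $$
Let $h\in h_0+\m^{e+2}$. Then $(\partial_jh)(\pi^ry)=F_j+\pi^{e+1}G_j$ with $G_j\in R_d$. We show that $h\notin\NI_d$.

Let $\tau$ be a new variable. Let $T$ be the quotient of
$$ \O[[y,\tau]]\big/(F_1+\pi^e\tau G_1,\dots,F_d+\pi^e\tau G_d) $$
by its $\pi$-power torsion. In $T$ we have $y_i^\mu=-\tau\sum_ja_{ij}G_j$. Hence $T/(\pi,\tau)$ is finite, and by completeness $T$ is a finite $\O[[\tau]]$-module.

The $d$ relations lie in the prime $\mathfrak q=(y,\tau)$, which has height $d+1$ and does not contain $\pi$. By Krull's height theorem they lie in a prime $\mathfrak q_0\subsetneq\mathfrak q$. The chain $\mathfrak q_0\subsetneq\mathfrak q\subsetneq(\pi,y,\tau)$ shows that $\dim T\geq2$. So the finite map $\O[[\tau]]\to T$ is injective, and some prime $\mathfrak r$ of $T$ lies over $(\tau-\pi)$.

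The ring $T/\mathfrak r$ is a local domain that is finite over $\O$ and contains $\O$. Embed it in $\overline\K$. The induced map $R_d\to T/\mathfrak r$ is local, so it is evaluation at a point $b\in\D_d$. Then $\pi^rb$ is a critical point of $h$. Finally,
$$ R_d[1/\pi]\big/(F_j+\pi^{e+1}G_j)_j=(T/(\tau-\pi))[1/\pi] $$
has finite dimension over $\K$. So the ideal on the left contains a nonzero polynomial in each single variable $y_i$, and the critical point is isolated.
\end{proof}

\subsection{Additive action: translations}

Away from the critical points, translations make the integral vanish. This is the usual principle of non-stationary phase. We need it uniformly in the function.

\begin{lemma}\label{nonstat}
Let $h_0\in R_d$, and let $U\subseteq B_d$ be a compact open set containing no critical point of $h_0$. There are $M$ and $m_0$ such that $\E_h(z;U)=0$ whenever $h\in h_0+\m^M$ and $m(z)\geq m_0$.
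\end{lemma}

\begin{proof}
Choose $\delta\geq 0$ with $\ord\nabla h_0\leq\delta$ on $U$, and put $M=\delta+2$. Then $\ord\nabla h\leq\delta$ on $U$ as well. Let $k=m(z)-\delta-1$. If $m(z)$ is large, then $2k\geq m(z)$ and the group $\pi^k\O^d$ acts on $U$ by translations. On the orbit of $a$ we have
$$ \psi(zh(a+\pi^ky))=\psi(zh(a))\,\psi(z\pi^k\nabla h(a)\cdot y)\qquad(y\in\O^d). $$
The last factor is a nontrivial character of $\O^d$, so each orbit contributes $0$.
\end{proof}

\noindent The same action handles a square. Let $l\geq0$ and $k=\max\{l+1,\lceil m(z)/2\rceil\}$. On a coset of $\pi^k\O$ in $\O$, the function $\psi(zy^2)$ is a root of unity times a character. Its integral over that coset is therefore $0$ or $q^{-k}$ times a root of unity. Hence
\begin{equation}\label{gauss}
v_q\left(\int_{b+\pi^{l+1}\O}\psi(zy^2)\,dy\right)\geq-\frac{m(z)}2-l-1\qquad(b\in\O).
\end{equation}
To split off squares we use the following integral form of the splitting lemma, which also holds for $p=2$. Write $y'=(y_2,\dots,y_d)$.

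\begin{lemma}\label{split}
Let $d\geq2$ and $H\in y_1^2+4\pi R_d$. There is a substitution $\Theta\equiv\mathrm{id}\bmod\pi R_d$ such that $H\circ\Theta=y_1^2+H'(y')$ with $H'\in R_{d-1}$. It induces a measure-preserving isometry of $B_d$ onto itself. If $H\in\NI_d$, then $H'\in\NI_{d-1}$.
\end{lemma}

\begin{proof}
Write $H=y_1^2+4\pi G$. The map $\xi\mapsto-2\pi(\partial_1G)(\xi,y')$ is a $\pi$-adic contraction of $\pi R_{d-1}$. Its fixed point $\xi$ satisfies $(\partial_1H)(\xi,y')=0$. So
$$ H(\xi+w,y')=H(\xi,y')+w^2(1+4\pi G_2(w,y'))\qquad\text{with }G_2\in R_d . $$
Solving $P+\pi P^2=G_2$ by contraction gives $1+4\pi G_2=(1+2\pi P)^2$ with $P\in R_d$. The substitution
$$ y\longmapsto\big((y_1-\xi)(1+2\pi P(y_1-\xi,y')),\,y'\big) $$
is the identity modulo $\pi$, so it defines an automorphism of $R_d$. Let $\Theta$ be its inverse and put $H'=H(\xi,y')$. Both $\Theta$ and $\Theta^{-1}$ have integral coefficients, so $\Theta$ is an isometry with unit Jacobian. If $b'$ is an isolated critical point of $H'$, then $\Theta(0,b')$ is an isolated critical point of $H$.
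\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

We argue by induction on $d$. Fix $\varepsilon>0$ and put $\lambda=\frac{d-1}2+\varepsilon$. If $d\geq2$, we assume Theorem \ref{thmC} in dimension $d-1$.

\begin{definition}
Let $h_0\in R_d$, and let $U\subseteq B_d$ be compact and open.
\begin{itemize}
\item[a)] $U$ is \emph{controlled} for $h_0$ if there are $M$ and $C_0$ such that $v_q(\E_h(z;U))\geq-\lambda m(z)-C_0$ for all $h\in\NI_d\cap(h_0+\m^M)$ and all $z\in\K$.
\item[b)] $U$ is \emph{contracting} for $h_0$ if $U=\Phi(B_d)$ for a chart $\Phi$ of cost $V$, and $h_0\circ\Phi\in\O+\pi^kR_d$ for an integer $k\geq1$ with $V\leq\lambda k$.
\end{itemize}
\end{definition}

\noindent By Lemma \ref{nonstat} and \eqref{trivial}, a compact open set without critical points of $h_0$ is controlled.

\begin{proposition}\label{cover}
Let $h_0$ lie in the closure of $\NI_d$. Then $B_d$ is a finite disjoint union of sets that are controlled or contracting for $h_0$.
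\end{proposition}

\begin{proof}
The set $B_d$ is compact, and two balls are either nested or disjoint. So it suffices to find, for each $a\in B_d$, a ball around $a$ in $B_d$ that has such a partition. After translating and subtracting a constant, we may assume $a=0$ and $h_0(0)=0$. Let $\mu\in\{1,2,\dots,\infty\}$ be the multiplicity of $h_0$ at $0$.

If $\mu=1$, a small ball contains no critical point and is controlled. From now on $\mu\geq2$. By Lemma \ref{persist}, the critical point $0$ is not isolated.

\smallskip\noindent\emph{Case 1: $d\leq\lambda\mu$.} Choose an integer $k\leq\mu$ with $d\leq\lambda k$. The chart $\Phi(y)=\pi y$ has cost $d$, and $h_0\circ\Phi\in\pi^kR_d$. So the ball $\Phi(B_d)$ is contracting.

This case covers $d=1$, where a non-isolated critical point has $\mu=\infty$. It also covers $d=2$ with $\mu\geq4$, and $d\geq3$ with $\mu\geq3$. Two cases remain.

\smallskip\noindent\emph{Case 2: $d\geq2$ and $\mu=2$.} After a change of coordinates in $\mathrm{GL}_d(\O)$, the coefficient $c$ of $x_1^2$ in $h_0$ is nonzero. Choose $l$ with $\pi^l\in4\pi c\O$, and consider the chart $\Phi(y)=(\pi^ly_1,\pi^{2l}y')$. Every monomial of $h_0$ other than $cx_1^2$ is sent into $\pi^{3l}R_d$. By \eqref{close}, each $h\in\NI_d\cap(h_0+\m^{3l})$ therefore satisfies
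$$ h\circ\Phi=c\pi^{2l}H\qquad\text{with }H\in\NI_d\cap(y_1^2+4\pi R_d). $$
Let $\Theta$ and $H'\in\NI_{d-1}$ be given by Lemma \ref{split}. We show that the ball $U=\pi^{2l+1}\O^d\subseteq\Phi(B_d)$ is controlled.

The set $\Phi^{-1}(U)$ is a union of cosets of $\pi^{l+1}\O^d$. Since $\Theta$ is an isometry, so is $\Theta^{-1}(\Phi^{-1}(U))$. Put $z'=c\pi^{2l}z$, so that $m(z')\leq m(z)$. Then $\E_h(z;U)$ is a fixed power of $q$ times a finite sum of products
$$ \left(\int_{b_1+\pi^{l+1}\O}\psi(z'y_1^2)\,dy_1\right)\cdot\E_{H'}(z';b'+\pi^{l+1}\O^{d-1}),\qquad(b_1,b')\in B_d . $$
By \eqref{gauss}, the first factor has valuation at least $-\frac12m(z)-l-1$. To the second factor we apply Lemma \ref{chart} with the chart $b'+\pi^ly'$, and then Theorem \ref{thmC} in dimension $d-1$. Its valuation is at least
$$ -\left(\lambda-\tfrac12\right)m(z)-C(\K,d-1,\varepsilon)-(d-1)l . $$
None of these constants depends on $h$, so $U$ is controlled.

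\smallskip\noindent\emph{Case 3: $d=2$ and $\mu=3$.} In the two-dimensional factorial ring $\K\{x\}$, the partial derivatives of $h_0$ generate an ideal of infinite codimension. So they have a common prime factor $u$. By \eqref{radical} we can write $h_0=ug_1$. Then $u$ divides $g_1\partial_1u$ and $g_1\partial_2u$. One of the $\partial_iu$ has smaller multiplicity than $u$, so $u$ divides $g_1$. Thus $h_0=u^2g$, and since $\mu=3$, both $u$ and $g$ have multiplicity $1$.

Near $0$, every critical point of $h_0$ lies on $u=0$. Indeed, it lies on $u^2g=0$ by \eqref{radical}, and where $g=0\neq u$ we have $\nabla h_0=u^2\nabla g\neq0$.

After scaling $u$ and changing coordinates in $\mathrm{GL}_2(\O)$, the linear part of $u$ is $x_2$. Let $\Psi$ be the local inverse of the map $x\mapsto(x_1,u(x))$, and put $\Psi_r(y)=\Psi(\pi^ry)$. For large $r$ we have
$$ \Psi_r\in\pi^r\big(y+(\pi R_2)^2\big)\qquad\text{and}\qquad g\circ\Psi_r\in R_2 . $$
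So $\Psi_r$ is a chart of cost $2r$ whose image is the ball $U=\pi^{r+1}\O^2$, and $h_0\circ\Psi_r\in y_2^2R_2$. We take $r$ so large that all critical points of $h_0$ in $U$ lie on $\Psi_r(\{y_2=0\})$.

Now dilate in the second coordinate only. For an integer $L\geq r/\varepsilon$, put $\Phi(y)=\Psi_r(y_1,\pi^Ly_2)$. This chart has cost $2r+L\leq\lambda\cdot2L$, and $h_0\circ\Phi\in\pi^{2L}R_2$. So $\Phi(B_2)$ is contracting. Its complement in $U$ is compact and open and contains no critical point, so it is controlled.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
For each $h_0$ in the closure of $\NI_d$, choose a partition as in Proposition \ref{cover}. Choose $M$ at least as large as the numbers $M$ of its controlled pieces and the numbers $k$ of its contracting pieces. By compactness, finitely many of the neighbourhoods $h_0+\m^M$ cover $\NI_d$. These involve only finitely many pieces. Let $C_0$ bound their constants, let $k_0\geq1$ bound their numbers $k$, and put $C=\max\{C_0,dk_0\}$.

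We prove $v_q(\E_h(z))\geq-\lambda m-C$ for all $h\in\NI_d$ at once, by induction on $m=m(z)$. For $m\leq k_0$ this follows from \eqref{trivial}. Let $m>k_0$. Choose one of the finitely many neighbourhoods that contains $h$, and split $\E_h(z)$ along the corresponding partition.

The controlled pieces satisfy the bound. Let $\Phi(B_d)$ be a contracting piece. By \eqref{close} we have $h\circ\Phi=b+\pi^kh'$ with $h'\in R_d$, and $h'\in\NI_d$ by Lemma \ref{chart}. Since $m(\pi^kz)=m-k$, the induction hypothesis gives
$$ v_q(\E_h(z;\Phi(B_d)))\geq-V-\lambda(m-k)-C\geq-\lambda m-C . $$
The ultrametric inequality completes the proof.
\end{proof}

\section{Isolated critical points}\label{sec2}

Throughout this section, $n\geq2$.

\subsection{Weights}

The following alternative is classical over $\C$. It is the first step in the classification of singularities, where the simple singularities are bounded by the simple elliptic ones \cite{AGV,Saito}. We include the proof because we need the coordinates to be defined over $\K$.

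\begin{lemma}\label{weights}
Let $f\in\K[[x_1,\dots,x_n]]$ satisfy $f(0)=0$ and have an isolated critical point at $0$. After a polynomial substitution over $\K$ that fixes $0$ and has invertible linear part, there are positive rational weights $w_1,\dots,w_n$ such that every monomial of $f$ has weight at least $1$ and one of the following holds.
\begin{itemize}
\item[a)] $\sum w_i\leq\frac{n-1}2$.
\item[b)] The origin is a simple singularity, $\sum w_i=\frac{n-1}2+\frac1\kappa$, and the part of $f$ of weight $1$ has no critical point other than $0$.
\end{itemize}
\end{lemma}

\begin{proof}
Only finitely many monomials have weight at most $1$. So we may use a formal substitution and truncate it at a high order afterwards. By the formal splitting lemma,
$$ f=g(x_1,\dots,x_d)+c_{d+1}x_{d+1}^2+\dots+c_nx_n^2, $$
where all $c_i\neq0$ and $g$ has multiplicity at least $3$. Give $x_{d+1},\dots,x_n$ weight $\frac12$. The first $d$ weights must then have sum at most $\frac{d-1}2$ in a), and sum $\frac{d-1}2+\frac1\kappa$ in b).

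If $d=0$, we have type $A_1$. If $d=1$ and $g$ has multiplicity $k+1$, we take $w_1=\frac1{k+1}$ and have type $A_k$. If $d\geq3$, the weights $\frac13$ give a).

Let $d=2$, and let $g_3$ be the cubic part of $g$. If $g_3=0$, the weights $(\frac14,\frac14)$ give a). If $g_3$ is squarefree, the weights $(\frac13,\frac13)$ give type $D_4$. Otherwise the repeated factor of $g_3$ is defined over $\K$, and we may assume $g_3=x_1x_2^2$ or $g_3=cx_2^3$.

Suppose that $g=x_1x_2^2+g_j+\cdots$, where $g_j$ is a form of degree $j\geq4$ and the dots have higher degree. Write $g_j=cx_1^j+x_2^2P+2x_1x_2Q$ with forms $P,Q$ of degree $j-2$. The substitution $(x_1-P,x_2-Q)$ replaces $g_j$ by $cx_1^j$. If $c=0$, then the Milnor number is at least $j$, and we continue with $j+1$. So we eventually reach $c\neq0$. The weights $(\frac1j,\frac{j-1}{2j})$ then have sum $\frac12+\frac1{2j}$ and give type $D_{j+1}$.

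Suppose that $g_3=cx_2^3$, and take $w_2=\frac13$. Consider the monomials $x_1^4$, $x_1^3x_2$, $x_1^5$ in this order. According to which is the first to occur in $g$, take $w_1=\frac14$, $\frac29$, or $\frac15$. This gives type $E_6$, $E_7$, or $E_8$, with $w_1+w_2-\frac12=\frac1{12}$, $\frac1{18}$, or $\frac1{30}$. If none of the three occurs, then $w_1=\frac16$ gives a).

In each case where we named a type, the part of weight $1$ is the normal form of that type, up to a linear change over $\overline\K$. Terms of higher weight do not change the type of a simple singularity \cite[Chapters 12 and 16]{AGV}.
\end{proof}

\subsection{Multiplicative action: dilations}

\begin{proposition}\label{local}
Let $f$ be $\K$-analytic near $a\in\K^n$, with $f(a)=0$. For every sufficiently small ball $U$ around $a$, one of the following holds.
\begin{itemize}
\item[a)] For each $\varepsilon>0$ there is $C$ such that $v_q(\E_f(z;U))\geq-(\frac{n-1}2+\varepsilon)m(z)-C$ for all $z$.
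\item[b)] The point $a$ is a simple singularity. There are positive integers $N$ and $W$ with $W/N=\frac{n-1}2+\frac1\kappa$ such that $\E_f(\pi^{-N}z;U)=q^{-W}\E_f(z;U)$ whenever $m(z)$ is large.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose first that $a$ is not an isolated critical point. On a small closed polydisc around $a$ over $\overline\K$, the critical locus is an affinoid variety. It has finitely many irreducible components, and hence finitely many isolated points. So $f(a+\pi^ry)\in\NI_n$ for all large $r$, and Theorem \ref{thmC} gives a).

Now let $a$ be an isolated critical point. Take the coordinates and weights of Lemma \ref{weights}, and rescale all coordinates by a high power of $\pi$. This identifies a neighbourhood of $a$ with $B_n$, by a map whose Jacobian has constant absolute value. It turns $f$ into a series $f_0\in R_n$. A power of each coordinate lies in the Jacobian ideal in $\K\{x\}$, so we may arrange that $0$ is the only critical point of $f_0$ in $\D_n$.

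Let $U$ be a ball around $a$ inside this neighbourhood. By Lemma \ref{nonstat}, $\E_f(z;U)$ is a fixed power of $q$ times $\E_{f_0}(z)$ when $m(z)$ is large. Bounded values of $m(z)$ are covered by \eqref{trivial}. So it suffices to treat $\E_{f_0}(z)$.

Let $N$ be a common denominator of the weights, and put $n_i=Nw_i$ and $W=\sum n_i$. Define
$$ \delta(x)\coloneqq(\pi^{n_1}x_1,\dots,\pi^{n_n}x_n),\qquad f_j\coloneqq\pi^{-jN}f_0\circ\delta^j,\qquad\Sigma\coloneqq B_n\setminus\delta(B_n). $$
Each $f_j$ lies in $R_n$ and has $0$ as its only critical point in $\D_n$. Splitting $B_n$ into $\Sigma$ and $\delta(B_n)$ gives
\begin{equation}\label{recursion}
\E_{f_j}(z)=\E_{f_j}(z;\Sigma)+q^{-W}\E_{f_{j+1}}(\pi^Nz).
\end{equation}

Suppose that we are in case a) of Lemma \ref{weights}, and put $\lambda=\frac{n-1}2+\varepsilon$. Then $W\leq\lambda N$. With $r=\max n_i$, the set $\Sigma$ is a finite union of balls $b+\pi^{r+1}\O^n$ with $\ord b\leq r$. The polydisc $b+\pi^r\D_n$ does not contain $0$, so $f_j(b+\pi^ry)\in\NI_n$. By Theorem \ref{thmC} there is a constant $C_1$, \emph{independent of $j$}, such that
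$$ v_q(\E_{f_j}(z;\Sigma))\geq-\lambda m(z)-C_1 . $$
Put $C=\max\{C_1,nN\}$. We claim that $v_q(\E_{f_j}(z))\geq-\lambda m(z)-C$ for all $j$. For $m(z)\leq N$ this follows from \eqref{trivial}. For $m(z)>N$ we use induction on $m(z)$: the last term of \eqref{recursion} has valuation at least $-W-\lambda(m(z)-N)-C\geq-\lambda m(z)-C$. This proves a).

Suppose that we are in case b) of Lemma \ref{weights}. Let $f_\infty$ be the part of $f_0$ of weight $1$. Then $f_j\equiv f_\infty\bmod\pi^jR_n$, and $f_\infty$ has no critical point in $\Sigma$. Apply Lemma \ref{nonstat} to $f_\infty$, and then to each of the finitely many $f_j$ outside the resulting neighbourhood of $f_\infty$. We obtain $m_0\geq N$ such that $\E_{f_j}(z;\Sigma)=0$ for all $j$ whenever $m(z)\geq m_0$.

Given $z$ with $m(z)\geq m_0$, let $j$ be minimal with $m(z)-jN<m_0$. Iterating \eqref{recursion} gives
$$ \E_{f_0}(z)=q^{-jW}\E_{f_j}(\pi^{jN}z),\qquad\E_{f_0}(\pi^{-N}z)=q^{-(j+1)W}\E_{f_{j+1}}(\pi^{jN}z). $$
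If $m(z)$ is large, then $j\geq m_0$, so $f_j\equiv f_{j+1}\bmod\pi^{m_0}R_n$. Since $m(\pi^{jN}z)<m_0$, the two integrals on the right are equal. This proves b).
\end{proof}

\noindent To pass from $\E_f$ to the coefficients $a_m$ we must average over $\O^\times$, and an average could lower valuations without bound. A second multiplicative action shows that it does not. The lemma is due to Igusa \cite[Theorem 8.4.1]{Igusa}; we recall the proof for analytic $f$.

\begin{lemma}\label{units}
Let $f$ be $\K$-analytic on a compact open set $U$. Suppose that $f$ vanishes on no nonempty open subset and that all its critical points lie in $f^{-1}(0)$. Then there is $e\geq1$ such that $\E_f(uz;U)=\E_f(z;U)$ for all $u\in1+\pi^e\O$ and $z\in\K$.
\end{lemma}

\begin{proof}
Let $g\colon Y\to U$ be a $\K$-analytic embedded resolution \cite{Hironaka}, as in \cite[(2.1)]{Seg1}. Every point of the compact manifold $Y$ has a coordinate neighbourhood on which
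$$ f\circ g=c\prod_iy_i^{N_i}\quad\text{with }N_1\geq1,\qquad|g^*dx|=c'\prod_i|y_i|^{\nu_i-1}\,dy, $$
for constants $c$ and $c'$. At a zero of $f\circ g$, this is achieved by absorbing an $N_1$-th root of a unit close to $1$ into $y_1$. At any other point, $f\circ g$ has nonzero differential and can be taken as $y_1$.

Cut $Y$ into finitely many disjoint compact open subsets of such neighbourhoods. Each of them is stable under $y_1\mapsto wy_1$ for all units $w$ close enough to $1$. This map preserves the measure and multiplies $f\circ g$ by $w^{N_1}$. The powers $w^{N_1}$ cover a neighbourhood of $1$, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

\begin{proof}[Proof of Theorem \ref{thmA}]
Choose a small ball $U\subseteq X$ around each $a\in X$. If $f(a)\neq0$, or if $f$ vanishes near $a$, we choose $U$ so that $\chi(\ac f)|f|^s$ is constant on it. Such a ball contributes an entire function to $Z_{f,\chi}$. Otherwise we choose $U$ so that $f(U)\subseteq\O$ and both Proposition \ref{local} and Lemma \ref{units} apply. This is possible by \eqref{radical}. Finitely many of these balls partition $X$, so we may assume that $X=U$ is a ball of the second kind.

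Put $t_0=q^{-s_0}$. Since $\re s_0\neq0,-1$, the relations \eqref{AZ} show that $t_0$ is a pole of $A_{f,\chi}$ of the same order. By Lemma \ref{units}, the coefficient $a_m$ is a linear combination of the values $\E_f(u\pi^{-m};U)$, where $u$ runs through a finite set. Neither this set nor the algebraic coefficients of the combination depend on $m$.

Suppose that a) holds in Proposition \ref{local}. Then for each $\varepsilon>0$ there is $C'$ with $v_q(a_m)\geq-(\frac{n-1}2+\varepsilon)m-C'$ for all $m$. So the series $A_{f,\chi}(t)$ converges in $\C_p$ on the disc $v_q(t)>\frac{n-1}2$. A rational function has no pole in a disc on which its Taylor series converges. By \eqref{valpole}, this contradicts $\re s_0<-\frac{n-1}2$.

So b) holds, and $a_{m+N}=q^{-W}a_m$ for all large $m$. Hence $(1-q^{-W}t^N)A_{f,\chi}(t)$ is a polynomial. It follows that $t_0$ has order one and that $\re s_0=-W/N=-\frac{n-1}2-\frac1\kappa$.
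\end{proof}

\noindent In terms of congruences, Theorem \ref{thmA} reads as follows. For arbitrary $f$, the optimal exponent is $\frac n2i$, up to a constant \cite{Seg2}.

\begin{corollary}
Let $n\geq3$, and let $f\in\O[x_1,\dots,x_n]$ be a nonconstant polynomial with no simple singularity in $\O^n$. Then there is a constant $c$ such that
$$ v_q(M_i(f))\geq\frac{n+1}2\,i-c\qquad\text{for all }i . $$
\end{corollary}

\begin{proof}
By \cite[Proposition 3.3]{Seg2}, if all poles of $Z_f$ have real part at least $l$, then $v_q(M_i(f))\geq(n+l)i-c$ for some $c$. By Theorem \ref{thmA} we may take $l=-\frac{n-1}2$.
\end{proof}

\section{Smallest poles of topological zeta functions}\label{sec3}

We deduce Theorem \ref{thmB} from Theorem \ref{thmA} in two steps. We first replace the germ by an algebraic one, and then pass to $p$-adic fields.

\subsection{Algebraic models}

\begin{lemma}\label{artin}
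Let $f$ be as in Theorem \ref{thmB} and let $M\geq2$. There are an affine \'etale neighbourhood $(X,o)$ of the origin in $\mathbb A^n_\C$ and a regular function $f'$ on $X$ with the following properties. The Taylor series of $f'$ at $o$ agrees with $f$ modulo $(x)^M$, and the topological zeta function of $f'$ at $o$ is $\Ztop_f$.
\end{lemma}

\begin{proof}
By \cite{Hironaka}, the function $f$ has a projective embedded resolution $Y\subseteq\mathbb P^r_{\C\{x\}}$ over $\Spec\C\{x\}$ that is an isomorphism over $f\neq0$. Its analytification resolves a small representative of $f$, with the same numerical data $(N_i,\nu_i)_{i\in S}$ and the same strata $F_I$. So it computes $\Ztop_f$.

Let $\mathcal H$ be the henselization of $\C[x]$ at the origin. For an $\mathcal H$-algebra $B$, let $\mathcal F(B)$ be the set of systems consisting of an element $\varphi\in B$ and finitely presented closed subschemes $E_i'\subseteq Y'\subseteq\mathbb P^r_B$, $i\in S$, subject to the following conditions.
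\begin{itemize}
\item[a)] $Y'$ is locally cut out by $r$ equations, and the ideal sheaf $\mathcal I_i$ of $E_i'$ in $Y'$ is locally principal.
\item[b)] $Y'\to\Spec B$ is an isomorphism over $\Spec B[1/\varphi]$.
\item[c)] $\varphi\,\mathcal O_{Y'}=\prod_i\mathcal I_i^{N_i}$ and $\operatorname{Fitt}_0(\Omega_{Y'/B})=\prod_i\mathcal I_i^{\nu_i-1}$.
\end{itemize}
These conditions are stable under base change and descend along filtered colimits. So $\mathcal F$ is a functor locally of finite presentation. Our resolution defines an element of $\mathcal F(\C[[x]])$. Artin's approximation theorem \cite[Theorem 1.12]{Artin} states that, for such a functor, every element of $\mathcal F(\C[[x]])$ is congruent modulo $(x)^M$ to an element of $\mathcal F(\mathcal H)$. Let $(f',Y',E_i')$ be such an element.

The closed fibres of $Y'$ and $Y$ coincide, and so do their strata $F_I$. Let $y$ be a closed point of this fibre. Since $M\geq2$, the schemes $Y'$ and $Y$ have the same cotangent space at $y$, which has dimension $n$. By a), the local ring of $Y'$ at $y$ has dimension at least $(n+r)-r=n$. So it is regular of dimension $n$. The local equations of the $E_i'$ through $y$ span the same lines in the cotangent space as those of the $E_i$. They are therefore part of a regular system of parameters.

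By properness, every closed point of $Y'$ lies in the closed fibre. So $Y'$ is regular and $\sum E_i'$ has simple normal crossings. By b) and c), $Y'$ is an embedded resolution of $f'$ with numerical data $(N_i,\nu_i)$. All of this descends to an affine \'etale neighbourhood of the origin. The two zeta functions are given by the same sum, which does not change if some $E_i'$ is split into its connected components.
\end{proof}

\subsection{Passing to $p$-adic fields}

Denef and Loeser \cite{DL} obtained $\Ztop_f$ as a limit of Igusa zeta functions. We need a form of their argument that keeps track of the orders of poles.

Let $\Lambda=\Z[\C^\times]$ be the group ring of $\C^\times$. For $e\geq0$, let $\ev_e\colon\Lambda\to\C$ be the ring homomorphism with $\ev_e[\beta]=\beta^e$. By Vandermonde's determinant, an element of $\Lambda$ that is killed by $\ev_e$ for all $e\geq1$ is zero.

\begin{lemma}\label{limit}
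Let $p$ be a prime, let $(N_i,\nu_i)_{i\in S}$ be finitely many pairs of positive integers, and let $c_I\in\Lambda$ for $I\subseteq S$. For $e\geq1$ and $q=p^e$, put
$$ Z_e(s)=\sum_I\ev_e(c_I)\prod_{i\in I}\frac{q-1}{q^{N_is+\nu_i}-1},\qquad Z_0(s)=\sum_I\ev_0(c_I)\prod_{i\in I}\frac1{N_is+\nu_i}. $$
Let $s_0\in\Q$ and $k\geq0$. If every $Z_e$ with $e\geq1$ has a pole of order at most $k$ at $s_0$, then so does $Z_0$.
\end{lemma}

\begin{proof}
Let $k_0$ be the number of $i$ with $N_is_0+\nu_i=0$. We may assume $k<k_0$. Define
$$ P(t)=\sum_Ic_I\prod_{i\in I}([p]-1)[p]^{-\nu_i}t^{N_i}\prod_{i\notin I}(1-[p]^{-\nu_i}t^{N_i})\ \in\Lambda[t]. $$
For $e\geq1$, applying $\ev_e$ and putting $t=q^{-s}$ gives $Z_e(s)\prod_{i\in S}(1-q^{-N_is-\nu_i})$. This function vanishes to order at least $k_0-k$ at $s_0$. So the first $k_0-k$ Taylor coefficients of $P$ at $t=[p^{-s_0}]$ are killed by every $\ev_e$ with $e\geq1$. Hence $(t-[p^{-s_0}])^{k_0-k}$ divides $P$ in $\Lambda[t]$.

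Since $\Q$ is divisible, there is a group homomorphism $\rho\colon\C^\times\to\Q$ with $\rho(p)=1$. It satisfies $\rho(p^{-s_0})=-s_0$. Define a ring homomorphism
$$ \Lambda[t]\longrightarrow\Q[s][[\tau]],\qquad[\beta]\longmapsto\exp(\rho(\beta)\tau),\quad t\longmapsto\exp(-s\tau). $$
The image of $t-[p^{-s_0}]$ is divisible by $s-s_0$, so the image of $P$ is divisible by $(s-s_0)^{k_0-k}$. The coefficient of $\tau^{|S|}$ in the image of $P$ is
$$ \sum_I\ev_0(c_I)\prod_{i\notin I}(N_is+\nu_i)=Z_0(s)\prod_{i\in S}(N_is+\nu_i). $$
This polynomial therefore vanishes to order at least $k_0-k$ at $s_0$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

\begin{proof}[Proof of Theorem \ref{thmB}]
Write $s_0=-\frac{n-1}2-\frac1\kappa$, where $\kappa$ is for now a positive rational number. Apply Lemma \ref{artin} with $M>\kappa+1$. The function $f'$ has finitely many isolated critical points on $X$. After shrinking $X$, it has none except possibly $o$.

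Choose a finitely generated ring $D\subset\C$ over which $X$, its \'etale coordinates, $o$, $f'$, and the resolution $Y'\to X$ are defined. We enlarge $D$ so that the following hold over $D$. The scheme $Y'$ is smooth over $D$ and proper over $X$. The divisor $\sum E_i'$ has relative simple normal crossings, and conditions b) and c) above hold. A prime $\ell$ is invertible, and the compactly supported $\ell$-adic cohomology of each $F_I$ is lisse over $\Spec D$.

By Cassels's embedding theorem \cite{Cassels}, a finitely generated subring of $\C$ embeds into $\Z_p$ for infinitely many $p$. Fix such an embedding of $D$. The Grothendieck--Lefschetz trace formula provides $c_I\in\Lambda$ with
$$ \ev_e(c_I)=\#F_I(\F_{p^e})\quad(e\geq1),\qquad\ev_0(c_I)=\chit(F_I(\C)). $$
For these $c_I$, the function $Z_0$ of Lemma \ref{limit} is $\Ztop_f$.

Let $\K_e$ be the unramified extension of $\Q_p$ of degree $e$, and put $q=p^e$. The \'etale coordinates identify the residue disc of $o$ over $\K_e$ with $B_n$, and $f'$ becomes an analytic function $f_e$ on $B_n$. The part of $Y'$ above this disc is the disjoint union of the residue discs of the points of the sets $F_I(\F_q)$. On such a disc there are coordinates $y\in B_n$ in which $f'$ has absolute value $\prod_{i\in I}|y_i|^{N_i}$ and the Jacobian has absolute value $\prod_{i\in I}|y_i|^{\nu_i-1}$. Integrating gives Denef's formula \cite[Theorem 3.1]{Denef}:
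$$ Z_{f_e}(s)=q^{-n}Z_e(s). $$

By Theorem \ref{thmA}, each $Z_e$ with $e\geq1$ has a pole of order at most one at $s_0$. By Lemma \ref{limit}, the pole of $\Ztop_f$ at $s_0$ has order one. The same lemma with $k=0$ shows that $s_0$ is a pole of some $Z_{f_e}$. By Theorem \ref{thmA}, this $f_e$ has a simple singularity with Coxeter number $\kappa$.

The map $D\to\Z_p$ is injective, and extending the base field changes neither the isolated critical points of $f'$ nor their types. So this singularity lies at $o$, and $f'$ has a simple singularity at $o$ over $\C$ with Coxeter number $\kappa$. Its Milnor number $\mu$ is the index of its type, which is less than $\kappa$. A germ with Milnor number $\mu$ is determined up to a change of coordinates by its $(\mu+1)$-jet \cite[Section I.2.2]{GLS}. Since $f\equiv f'\bmod(x)^M$ and $M>\mu+1$, the germ $f$ has a simple singularity of the same type.
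\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AGV} V. I. Arnold, S. M. Gusein-Zade, and A. N. Varchenko, \emph{Singularities of differentiable maps, Vol. I}, Birkh\"auser, 1985.

\bibitem{Artin} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969), 23--58.

\bibitem{Cassels} J. W. S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. \textbf{14} (1976), 193--198.

\bibitem{Denef} J. Denef, \emph{On the degree of Igusa's local zeta function}, Amer. J. Math. \textbf{109} (1987), 991--1008.

\bibitem{DenRep} J. Denef, \emph{Report on Igusa's local zeta function}, S\'em. Bourbaki 741, Ast\'erisque \textbf{201--203} (1991), 359--386.

\bibitem{DL} J. Denef and F. Loeser, \emph{Caract\'eristiques d'Euler--Poincar\'e, fonctions z\^eta locales et modifications analytiques}, J. Amer. Math. Soc. \textbf{5} (1992), 705--720.

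\bibitem{dFM} T. de Fernex and M. Musta\c{t}\u{a}, \emph{Limits of log canonical thresholds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 491--515.

\bibitem{GLS} G.-M. Greuel, C. Lossen, and E. Shustin, \emph{Introduction to singularities and deformations}, Springer, 2007.

\bibitem{Hironaka} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero}, Ann. of Math. \textbf{79} (1964), 109--326.

\bibitem{HS} C. Huneke and I. Swanson, \emph{Integral closure of ideals, rings, and modules}, Cambridge University Press, 2006.

\bibitem{Igusa} J. Igusa, \emph{An introduction to the theory of local zeta functions}, AMS/IP Studies in Advanced Mathematics 14, 2000.

\bibitem{Kar} V. N. Karpushkin, \emph{A theorem concerning uniform estimates of oscillatory integrals when the phase is a function of two variables}, J. Soviet Math. \textbf{35} (1986), 2809--2826.

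\bibitem{LSV} A. Lemahieu, D. Segers, and W. Veys, \emph{On the poles of topological zeta functions}, Proc. Amer. Math. Soc. \textbf{134} (2006), 3429--3436.

\bibitem{PR} J. M. Petschick and T. Reunbrouck, \emph{Small poles of local zeta functions of groups and algebras}, arXiv:2611.41710.

\bibitem{Reu} T. Reunbrouck, \emph{$p$-Adic asymptotic subalgebra enumeration}, arXiv:2605.20422.

\bibitem{Saito} K. Saito, \emph{Einfach-elliptische Singularit\"aten}, Invent. Math. \textbf{23} (1974), 289--325.

\bibitem{Seg1} D. Segers, \emph{On the smallest poles of Igusa's $p$-adic zeta functions}, Math. Z. \textbf{252} (2006), 429--455; arXiv:math/0509042.

\bibitem{Seg2} D. Segers, \emph{Lower bound for the poles of Igusa's $p$-adic zeta functions}, Math. Ann. \textbf{336} (2006), 659--669; arXiv:math/0509043.

\bibitem{Seg3} D. Segers, \emph{A vanishing result for Igusa's $p$-adic zeta functions with character}, Bull. Belg. Math. Soc. Simon Stevin \textbf{14} (2007), 735--754.

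\bibitem{SVV} D. Segers, L. Van Proeyen, and W. Veys, \emph{The motivic zeta function and its smallest poles}, J. Algebra \textbf{317} (2007), 851--866.

\bibitem{SV} D. Segers and W. Veys, \emph{On the smallest poles of topological zeta functions}, Compos. Math. \textbf{140} (2004), 130--144; arXiv:math/0305235.

\bibitem{Yano} T. Yano, \emph{On the theory of $b$-functions}, Publ. Res. Inst. Math. Sci. \textbf{14} (1978), 111--202.

\end{thebibliography}

\end{document}
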